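# The un-inverted Parisi formula for arbitrary spins and non-convex interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We write the limit free energy of multi-species mean-field spin glasses as a maximum over martingales, for arbitrary bounded scalar spins and with no convexity assumption on the covariance function. This was known for convex models and for ±1 spins. We also prove a Hopf-type variational formula for non-convex vector spin glasses with arbitrary bounded spins. Both results come from a finite-dimensional theorem: once its averaged Gibbs measure is prescribed, a Gaussian free energy is a concave function of the covariance. The proofs do not use the Parisi formula, ultrametricity or viscosity solutions.

## 1. Introduction

### 1.1 Models

For matrices, $A\cdot A'$ and $|A|$ denote the Frobenius product and norm, and $\preceq$ is the positive semidefinite order. Relative entropy is denoted by $\operatorname{Ent}(\cdot|\cdot)$.

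Let $\mathscr S$ be a finite set of species. Let $(I_{N,s})_{s\in\mathscr S}$ partition $\{1,\dots,N\}$, with $|I_{N,s}|/N\to\lambda_s>0$. Let $P_s$ be probability measures on the closed unit ball $\mathbb B\subset\mathbb R^D$. Under $P_N$ the spins are independent, and $\sigma_i\sim P_s$ for $i\in I_{N,s}$. Let $H_N$ be the centered Gaussian field with
$$\mathbb E H_N(\sigma)H_N(\tau)=N\xi(R(\sigma,\tau)),\qquad R(\sigma,\tau)=\frac1N\sum_i\sigma_i\tau_i^{\mathsf T},\qquad \xi(A)=\sum_{m\ge1}\mathsf C_m\cdot A^{\otimes m},$$
where $\mathsf C_m\succeq0$ and $\sum_m|\mathsf C_m|x^m<\infty$ for all $x>0$. Put $M=\sup_{|A|\le1}|\nabla\xi(A)|$. Termwise differentiation gives
$$0\preceq A\preceq A'\ \Longrightarrow\ 0\preceq\nabla\xi(A)\preceq\nabla\xi(A').\tag{1.1}$$

Let $\hat\nu(\sigma)=(\hat\nu_s(\sigma))_s$ be the empirical laws of the spins in each species. For a weakly continuous function $U$ of these laws, set
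$$F_N=\frac1N\mathbb E\log\int e^{H_N(\sigma)+NU(\hat\nu(\sigma))}\,dP_N(\sigma).$$
The term $U$ covers external fields, ferromagnetic couplings and self-overlap corrections.

In a **scalar model** the spins lie in $[-1,1]$, the overlap is the vector $(N^{-1}\sum_{i\in I_{N,s}}\sigma_i\tau_i)_s$, and $\xi$ is an entire power series on $\mathbb R^{\mathscr S}$ with nonnegative coefficients and $\xi(0)=0$. This is a special case of the above: take $D=|\mathscr S|$, put species $s$ on the $s$-th axis, and take each $\mathsf C_m$ diagonal.

### 1.2 Previous results

- Mourrat [1] rewrote the Parisi formula as a supremum over martingales, for one species of ±1 spins.
- Chen, Issa and Mourrat [2, Theorem 1.5] extended this to scalar models with general $P_s$, when $\xi$ is **convex** on $\mathbb R_+^{\mathscr S}$. They conjectured that their formula holds without convexity. Issa [3] gave an abstract dual formula for convex vector models.
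- Boursier and Mourrat [4] proved the martingale formula for non-convex scalar models with **±1 spins** and external fields. They use the convexity of a single-spin functional at fixed magnetization, extending the centered case of [5, 6].
- For non-convex vector models, Ho [7] proved that the free energy converges. Chen, Ho and Issa [8] expressed the limit through a family of viscosity solutions of infinite-dimensional Hamilton–Jacobi equations, indexed by the empirical spin law.

For non-convex $\xi$, the Hopf formula for such solutions requires a convex initial condition. To my knowledge, among product measures this was available only for ±1 spins. See [9] for a recent account, which also covers spherical models.

### 1.3 New results

Consider a scalar model and fix $T_s>0$ with $T_s\ge\partial_s\xi(\lambda)$. Let $B$ be a standard Brownian motion with completed filtration $(\mathcal B_t)$. Let $\Pi$ be the set of families $\pi=(\pi_s)_s$, where $\pi_s$ is a $\mathcal B_{T_s}$-measurable random probability measure on $[-1,1]$. Equivalently, $\pi_s$ is the terminal value of a measure-valued martingale. Set
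$$\alpha_s(t)=\mathbb E\Big[\int\sigma\,d\pi_s\,\Big|\,\mathcal B_t\Big],\quad\gamma_s(t)=\mathbb E\,\alpha_s(t)^2,\quad\nu_s=\mathbb E\pi_s,\quad\bar r_s=\int\sigma^2d\nu_s .$$
Writing $\lambda r=(\lambda_sr_s)_s$, define
$$\mathcal O_\pi(r)=\xi(\lambda\bar r)-\xi(\lambda r)-\sum_s\lambda_s\int_0^{T_s}\big(\bar r_s-\max\{r_s,\gamma_s(t)\}\big)\,dt .$$

**Theorem 1 (un-inverted formula).** *For every scalar model,*
$$\lim_{N\to\infty}F_N=\max_{\pi\in\Pi}\Big\{U(\nu)+\sum_s\lambda_s\mathbb E\big[\alpha_s(T_s)B_{T_s}-\operatorname{Ent}(\pi_s|P_s)\big]+\frac12\min_{r\in[0,1]^{\mathscr S}}\mathcal O_\pi(r)\Big\}.$$

To compare with earlier formulas, take the self-overlap correction $U(\nu)=-\frac12\xi(\lambda\bar r)$, and let $\phi_s(x)=\log\int e^{x\sigma-T_s\sigma^2/2}dP_s$. Optimizing $\pi_s$ at fixed mean gives a maximum over real martingales:
$$\max_\alpha\Big\{\sum_s\lambda_s\mathbb E\big[\alpha_s(T_s)B_{T_s}-\phi_s^*(\alpha_s(T_s))\big]+\frac12\min_r\Big[\sum_s\lambda_s\int_0^{T_s}\!\max\{r_s,\gamma_s\}\,dt-\xi(\lambda r)\Big]\Big\}.$$
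Up to normalization, this is the martingale formula conjectured in [2] for the free energy itself (the case $\mu=\delta_0$ there). For ±1 spins it is the formula of [4]. For one species of ±1 spins it reduces to that of [1], by the time change $t\mapsto\xi'(t)$ and convex duality. The uniqueness statement of [1] cannot hold in the generality of Theorem 1, as the low-temperature Curie–Weiss model shows.

The main tool is the following. Let $\mathsf n$ be a probability measure with finite support $\Omega$. Let $0=\zeta_0\le\zeta_1\le\dots\le\zeta_{K+1}=1$ and $w_k=\zeta_{k+1}-\zeta_k$. Let $h_0,\dots,h_K$ be centered Gaussian vectors in $\mathbb R^\Omega$ with covariances $\Sigma=(\Sigma_0,\dots,\Sigma_K)$. For $x\in\mathbb R^\Omega$, define
$$\Phi_K(x)=\log\sum_\sigma\mathsf n(\sigma)e^{x(\sigma)},\qquad\Phi_{k-1}(x)=\frac1{\zeta_k}\log\mathbb E\,e^{\zeta_k\Phi_k(x+h_k)}\quad(0\le k\le K).$$
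Here and below, $\zeta^{-1}\log\mathbb Ee^{\zeta Z}$ means $\mathbb EZ$ when $\zeta=0$.

**Theorem 2 (concavity in the covariance).** *The function*
$$\Sigma\longmapsto\min_{b\in\mathbb R^\Omega}\{\Phi_{-1}(b)-\mathsf n\cdot b\}$$
*is jointly concave on tuples of positive semidefinite matrices.*

If a group acts transitively on $\Omega$ and preserves $\mathsf n$ and $\Sigma$, the minimum is at $b=0$. For example, the zero-field Gaussian Edwards–Anderson free energy on any finite graph is jointly concave in the variances of the couplings.

Let $\mathcal Q$ be the set of step paths $q=\sum_{k=0}^Kq_k\mathbf 1_{[\zeta_k,\zeta_{k+1})}$, with $D\times D$ matrices $0\preceq q_0\preceq\dots\preceq q_K$. Put $(p,q)=\int_0^1p\cdot q$. For $\mathsf n$ finitely supported in $\mathbb B^N$ and $t\ge0$, take
$$\Sigma_0=N\big(t\xi(R)+q_0\cdot R\big),\qquad\Sigma_k=N(q_k-q_{k-1})\cdot R\quad(k\ge1),$$
and define
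$$G_N(t,q;\mathsf n)=\frac1N\Big[\sum_k\int\Sigma_k(\sigma,\sigma)\,d\mathsf n-2\min_b\{\Phi_{-1}(b)-\mathsf n\cdot b\}\Big].\tag{1.2}$$
For $\nu=(\nu_s)_s$, set
$$\psi_{\nu_s}(q)=G_1(0,q;\nu_s),\qquad\psi_\nu=\sum_s\lambda_s\psi_{\nu_s},\qquad\bar p_\nu=\sum_s\lambda_s\int\sigma\sigma^{\mathsf T}d\nu_s .$$
By (4.3) below, $\psi_{\nu_s}(q)$ extends by continuity to all probability measures $\nu_s$ on $\mathbb B$. Finally, let
$$g(\nu)=\sup_{p\in\mathcal Q,\ p\preceq\bar p_\nu}\ \inf_{q\in\mathcal Q}\Big\{\psi_\nu(q)-(p,q)+\int_0^1\xi(p)\Big\}.$$

**Theorem 3 (vector spins).** *For every model of Section 1.1,*
$$\lim_{N\to\infty}F_N=\max_\nu\Big\{U(\nu)-\sum_s\lambda_s\operatorname{Ent}(\nu_s|P_s)+\tfrac12\xi(\bar p_\nu)-\tfrac12g(\nu)\Big\}.$$

This replaces the viscosity solutions in [8] by a variational formula. I do not claim a martingale formula when the overlap is a full matrix.

**Borrowed ideas.** Fixing the empirical law follows [4, 8]. Log-concavity of the disorder given one sampled configuration was exploited by Aronow and Lopatto [10]. Lemma 4 uses the $L^2$ method, with a gain of a factor 2 in the spirit of [11]. The tangent-plane argument is related to the convex selection principle of [12]. Lemma 7 adapts the control representation of [13, 14] and its use in [1].

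## 2. The recursion

Fix $b\in\mathbb R^\Omega$. Define a Markov chain by $x_{-1}=b$ and $x_k=x_{k-1}+h_k$, where the Gaussian law of $h_k$ is tilted by the density $e^{\zeta_k(\Phi_k(x_k)-\Phi_{k-1}(x_{k-1}))}$. Then sample $\sigma$ from the probability vector $\nabla\Phi_K(x_K)$. Write $\mathbf E$ for the resulting expectation, and $\mathcal F_k$ for the σ-algebra generated by $x_{-1},\dots,x_k$.

Differentiating the recursion shows that $\pi_k=\nabla\Phi_k(x_k)$ is a martingale. It is therefore the conditional law of $\sigma$ given $\mathcal F_k$. We write $\langle\cdot\rangle_k$ for integration of a pair $(\sigma,\sigma')$ against $\pi_k^{\otimes2}$. A second differentiation gives
$$\nabla^2\Phi_{k-1}(x_{k-1})=\mathbf E[\nabla^2\Phi_k(x_k)|\mathcal F_{k-1}]+\zeta_k\operatorname{Cov}(\pi_k|\mathcal F_{k-1}).\tag{2.1}$$
With $C(\pi)=\operatorname{diag}\pi-\pi\pi^{\mathsf T}$, backward induction yields
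$$\zeta_{k+1}C(\pi_k)\preceq\nabla^2\Phi_k(x_k)\preceq C(\pi_k)\tag{2.2}$$
and
$$\nabla^2\Phi_k(x_k)+\zeta_k\pi_k\pi_k^{\mathsf T}=\operatorname{diag}\pi_k-\sum_{l\ge k}w_l\,\mathbf E[\pi_l\pi_l^{\mathsf T}|\mathcal F_k].$$
By this identity and Gaussian interpolation, for $j<k$ the derivative of the function $\Phi_j$ with respect to $\Sigma_k$, in the direction $\delta$ and at the point $x_j$, is
$$\frac12\mathbf E\Big[\delta(\sigma,\sigma)-\sum_{l\ge k}w_l\langle\delta(\sigma,\sigma')\rangle_l\,\Big|\,\mathcal F_j\Big].\tag{2.3}$$
This holds along any segment of positive semidefinite matrices, with one-sided derivatives at the ends.

The function $\Phi_{-1}(b)-\mathsf n\cdot b$ is unchanged when a constant is added to $b$. Modulo constants, it is strictly convex by (2.1). It is also coercive, since $\Phi_{-1}\ge\Phi_K$ by Jensen's inequality. Its minimizer is thus unique modulo constants, continuous in $(\Sigma,\zeta)$, and characterized by
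$$\sigma\text{ has law }\mathsf n\text{ under }\mathbf E.\tag{2.4}$$
From now on the chain starts at this minimizer. By (2.3), (2.4) and the envelope theorem, the bracket in (1.2), viewed as a function of general covariances, has derivative
$$\sum_lw_l\,\mathbf E\big\langle(\delta_0+\dots+\delta_l)(\sigma,\sigma')\big\rangle_l\tag{2.5}$$
in the direction $(\delta_0,\dots,\delta_K)$.

## 3. Proof of Theorem 2

### 3.1 One level

Let $\Omega=\{1,\dots,d\}$ and $L(x)=\log\sum_i\mathsf n_ie^{x_i}$.

**Lemma 4.** *Let $Y\in\mathbb R^d$ be an affine image of a random vector with a log-concave density, and let $h\sim\mathcal N(0,\Sigma)$ be independent of $Y$. Then*
$$\Sigma\mapsto\min_b\{\mathbb EL(b+Y+h)-\mathsf n\cdot b\}$$
*is concave.*

*Proof.* By continuity we may take $\Sigma$ positive definite.

*Step 1: the second derivative.* The function being minimized is smooth in $(\Sigma,b)$. Modulo constants, it is coercive in $b$, with positive definite Hessian. Let $b$ be the minimizer and $\rho$ the density of $b+Y+h$. This density is smooth and positive, and it is log-concave by Prékopa's theorem. By the implicit function theorem, the second derivative of the minimum in a symmetric direction $A$ is
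$$\min_{c\in\mathbb R^d}\int\Big(\tfrac14\nabla^4L[A,A]+\nabla^3L[A,c]+\nabla^2L[c,c]\Big)\rho .$$

Put $\pi=\nabla L$ and $\bar e_i=e_i-\pi$. Then $\nabla\pi_i=\pi_i\bar e_i$ and $C:=\nabla^2L=\sum_i\pi_i\bar e_i\bar e_i^{\mathsf T}$. Put $\bar A_{ij}=\bar e_i\cdot A\bar e_j$, and for any matrix $\kappa$ put $\|\kappa\|_\pi^2=\sum_{i,j}\pi_i\pi_j\kappa_{ij}^2$.

The derivatives of $L$ are the cumulants of $e_I$ for $I\sim\pi$. So the expression in parentheses equals
$$\operatorname{Var}_\pi\big(\tfrac12\bar A_{II}+c_I\big)-\tfrac12\|\bar A\|_\pi^2 .$$
Now $\frac12\bar A_{ii}=\frac12A_{ii}-(A\pi)_i+\frac12\pi\cdot A\pi$. The first term can be absorbed into $c_i$, and the last does not depend on $i$. With $f=A\pi$, we must therefore prove
$$\min_c\int(f-c)\cdot C(f-c)\,\rho\le\frac12\int\|\bar A\|_\pi^2\,\rho.\tag{3.1}$$

*Step 2: duality.* Let $\mathcal H$ be the Hilbert space of maps $u:\mathbb R^d\to\mathbb R^d/\mathbb R\mathbf 1\cong\mathbf 1^\perp$ with $\|u\|_{\mathcal H}^2=\int u\cdot Cu\,\rho<\infty$. The matrix $C$ is invertible on $\mathbf 1^\perp$. For $u\in C_c^\infty$, define
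$$\mathcal Lu=-(\rho C)^{-1}\sum_k\partial_k(\rho C\,\partial_ku).$$
Constant maps are orthogonal to the range of $\mathcal L$.

Conversely, let $\omega\in\mathcal H$ be orthogonal to this range. Then $\mathcal L\omega=0$ in distributions. Since $\mathcal L$ is $-\Delta$ plus a first-order operator with smooth coefficients, $\omega$ is smooth by elliptic regularity. Testing against $\chi^2\omega$, with $\chi\in C_c^\infty(\mathbb R^d)$, and using Cauchy–Schwarz gives
$$\int\chi^2\sum_k\partial_k\omega\cdot C\partial_k\omega\,\rho\le4\|\nabla\chi\|_\infty^2\|\omega\|_{\mathcal H}^2 .$$
Letting $\chi\to1$ with $\|\nabla\chi\|_\infty\to0$ shows that $\omega$ is constant.

The range of $\mathcal L$ is thus dense in the orthogonal complement of the constants. So (3.1) follows if, for all $u\in C_c^\infty$,
$$(f,\mathcal Lu)_{\mathcal H}^2\le\frac12\|\mathcal Lu\|_{\mathcal H}^2\int\|\bar A\|_\pi^2\,\rho.\tag{3.2}$$

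*Step 3: Bochner's identity.* Set $\rho_i=\pi_i\rho$ and $v_i=\nabla u_i-\sum_j\pi_j\nabla u_j$, so that $\sum_i\pi_iv_i=0$. Then $\mathcal Lu$ is represented by the vector with entries $-\rho_i^{-1}\operatorname{div}(\rho_iv_i)$, which has $\pi$-mean zero. Two integrations by parts give
$$\|\mathcal Lu\|_{\mathcal H}^2=\sum_i\int\frac{(\operatorname{div}(\rho_iv_i))^2}{\rho_i}=\sum_i\int\Big(\operatorname{tr}\big((\nabla v_i)^2\big)+v_i\cdot\nabla^2(-\log\rho_i)v_i\Big)\rho_i,$$
where $\nabla v_i$ is the Jacobian matrix. We bound both terms using $\kappa_{ij}=v_i\cdot\bar e_j$.

First, $\nabla^2(-\log\rho_i)=C+\nabla^2(-\log\rho)\succeq C$, and $\sum_i\pi_i\,v_i\cdot Cv_i=\sum_{i,j}\pi_i\pi_j\kappa_{ij}^2$.

Second, $\nabla v_i=S_i-\Theta$, where
$$S_i=\nabla^2u_i-\sum_j\pi_j\nabla^2u_j,\qquad\Theta=\sum_j\pi_jv_j\bar e_j^{\mathsf T}.$$
The $S_i$ are symmetric and $\sum_i\pi_iS_i=0$. Hence
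$$\sum_i\pi_i\operatorname{tr}\big((\nabla v_i)^2\big)\ge\operatorname{tr}(\Theta^2)=\sum_{i,j}\pi_i\pi_j\kappa_{ij}\kappa_{ji}.$$
With $\kappa^{\rm s}=(\kappa+\kappa^{\mathsf T})/2$, the two bounds add up to
$$\|\mathcal Lu\|_{\mathcal H}^2\ge2\int\|\kappa^{\rm s}\|_\pi^2\,\rho.\tag{3.3}$$

On the other hand, $\nabla f_i=\sum_jA_{ij}\pi_j\bar e_j$, so
$$(f,\mathcal Lu)_{\mathcal H}=\sum_i\int\nabla f_i\cdot v_i\,\rho_i=\int\sum_{i,j}\pi_i\pi_jA_{ij}\kappa_{ij}\,\rho=\int\sum_{i,j}\pi_i\pi_j\bar A_{ij}\kappa^{\rm s}_{ij}\,\rho .$$
The last equality holds because $\kappa$ has $\pi$-mean zero in each index and $\bar A$ is symmetric. Cauchy–Schwarz and (3.3) give (3.2). ∎

Since $\beta^{-1}L(\beta x)\to\max_ix_i$ uniformly as $\beta\to\infty$, rescaling shows that Lemma 4 also holds with $L$ replaced by the maximum.

### 3.2 Several levels

By continuity, assume $0<\zeta_1<\dots<\zeta_K<1$. We use a finite version of Ruelle's cascade. A Gumbel variable $\eta$, defined by $\mathbb P(\eta\le x)=\exp(-e^{-x})$, has a log-concave density, and $\mathbb Ee^{\theta\eta}<\infty$ for $\theta<1$. Independent copies satisfy
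$$\max_j(a_j+\eta_j)\overset{d}=\log\sum_je^{a_j}+\eta.\tag{3.4}$$

Consider the tree with leaves $\ell\in\prod_{k=1}^K\{1,\dots,n_k\}$, and let $\ell|k$ be the ancestor of $\ell$ at depth $k$. Using independent copies of the $h_k$ and of $\eta$, set
$$h(\sigma,\ell)=\sum_{k=0}^Kh_k^{\ell|k}(\sigma),\qquad Y(\sigma,\ell)=\log\mathsf n(\sigma)+\eta_{\ell,\sigma}+\sum_{k=1}^K\frac{\eta_{\ell|k}-\log n_k}{\zeta_k}.$$
The covariance of $h$ is linear in $\Sigma$. Apply the maximum version of Lemma 4 on the set of pairs $(\sigma,\ell)$, with the measure $\mathsf n\otimes\text{uniform}$. By convexity and invariance under tree automorphisms, we may restrict to $b$ independent of $\ell$. Thus
$$\Sigma\mapsto\inf_{b\in\mathbb R^\Omega}\Big\{\mathbb E\max_{\sigma,\ell}\big(b(\sigma)+Y(\sigma,\ell)+h(\sigma,\ell)\big)-\mathsf n\cdot b\Big\}\quad\text{is concave.}\tag{3.5}$$

Let $Z_k(x)$ be the maximum over the subtree below a vertex of depth $k$, when the field accumulated up to that vertex is $x$. The expectation in (3.5) is $\mathbb EZ_0(b+h_0)$. By (3.4), $Z_K(x)\overset d=\Phi_K(x)+\eta$ and
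$$Z_{k-1}(x)\overset d=\frac1{\zeta_k}\log\Big(\frac1{n_k}\sum_{j\le n_k}W_j\Big)+\frac\eta{\zeta_k},$$
where the $W_j$ are independent copies of $e^{\zeta_kZ_k(x+h_k)}$, independent of $\eta$.

Put $f_k(x)=\zeta_k^{-1}\log\mathbb Ee^{\zeta_kZ_k(x)}$. These functions are 1-Lipschitz for the supremum norm, and they are finite by backward induction because $\zeta_{k-1}<\zeta_k$. Also, $f_K-\Phi_K$ is constant. As $n_k\to\infty$ with $n_{k+1},\dots,n_K$ fixed, the $L^1$ law of large numbers gives
$$f_{k-1}(x)\to\frac1{\zeta_k}\log\mathbb Ee^{\zeta_kf_k(x+h_k)}+c_k,$$
where $c_k$ depends only on $\zeta$. For $k=1$, uniform integrability holds because the logarithm of the average lies between the average of the $\log W_j$ and the average of the $W_j$.

Send $n_1\to\infty$, then $n_2\to\infty$, and so on. By dominated convergence, the expectation in (3.5) tends to $\Phi_{-1}(b)+c(\zeta)$. Given three tuples $\Sigma$, a diagonal argument provides one sequence of trees along which this convergence is locally uniform in $b$ for all three. The functions in braces in (3.5) are convex, and their limit is coercive modulo constants, so the infima converge. Hence the concavity inequality passes to the limit. ∎

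## 4. Proof of Theorem 3

### 4.1 Tangent planes and continuity

For the chain defining $G_N(t,q;\mathsf n)$, put $m_k=\mathbf E[\sigma|\mathcal F_k]$ and
$$Q_k=\langle R\rangle_k=R(m_k,m_k),\qquad p_k=\mathbf EQ_k,\qquad p=\sum_kp_k\mathbf 1_{[\zeta_k,\zeta_{k+1})}.$$
Since $(m_k)$ is a martingale, $p\in\mathcal Q$ and $p\preceq\mathbf ER(\sigma,\sigma)$. In particular $\operatorname{tr}p\le1$.

Inserting a level with zero covariance changes neither $G_N$ nor $p$. So any two paths can be written with the same $\zeta$. By Theorem 2, $G_N$ is jointly convex in $(t,q)$, and (2.5) gives
$$G_N(t',q';\mathsf n)\ge G_N(t,q;\mathsf n)+(t'-t)\sum_kw_k\mathbf E\langle\xi(R)\rangle_k+(p,q'-q),\tag{4.1}$$
$$|G_N(t,q';\mathsf n)-G_N(t,q;\mathsf n)|\le\|q'-q\|_{L^1}.\tag{4.2}$$
In particular, $G_N$ does not depend on how the step path is represented.

Let $\mathsf d(\mathsf n,\mathsf n')$ be the transport distance with cost $N^{-1}\sum_i|\sigma_i-\tau_i|$. Then
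$$|G_N(t,q;\mathsf n)-G_N(t,q;\mathsf n')|\le2(tM+\|q\|_{L^1})\,\mathsf d(\mathsf n,\mathsf n').\tag{4.3}$$
To see this, use an optimal coupling as reference measure, and interpolate linearly between the covariances built from its two coordinates (a similar interpolation appears in [8]). At each end, the minimizer $b$ for the corresponding marginal satisfies (2.4) for the coupling. So the end values are the two terms in (4.3). Along the interpolation, each replica has the law of the coupling by (2.4). Hence (2.5) gives the bound.

### 4.2 Concentration of the overlap

An *orbit* is an orbit in $\mathbb B^N$ of the permutations of sites that preserve species. Let $\mathsf u$ be the uniform measure on an orbit. By symmetry, $b=0$ is optimal for every $(t,q)$. The matrix $\bar p=R(\sigma,\sigma)$ is constant on the orbit, and
$$\frac1N\mathbb E\log\int e^{H_N}d\mathsf u=\tfrac12\xi(\bar p)-\tfrac12G_N(1,0;\mathsf u).\tag{4.4}$$

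For $K\ge1$, let $w=1/(K+1)$ and $a=K^{-2}$. Let $q^K$ be the path with $\zeta_k=kw$ and $q_k=kaI$.

**Lemma 5.** *For the chain defining $G_N(1,q^K;\mathsf u)$, along any sequence of orbits,*
$$\limsup_{N\to\infty}\sum_{k=0}^Kw\,\mathbf E\langle|R-p_k|\rangle_k\le\varepsilon_K:=4w+\sqrt{2Dw(1+\log K)}.$$

*Proof.* Implicit constants may depend on $K$, $D$ and $\xi$. Put $d_k=\operatorname{tr}(p_{k+1}-p_k)$, so that $\sum_{k<K}d_k\le1$.

*Step 1: fluctuations of $Q_k$.* Fix $1\le k\le K$ and a symmetric matrix $A$ with $|A|\le1$. Put $V_k=w\sum_{l\ge k}\mathbf E[Q_l|\mathcal F_{k-1}]$, and $V_{K+1}=0$. Replace $h_k(\sigma)$ by $\sum_i\sigma_i\cdot(\sqrt aI+\theta A)z_i$, with independent standard Gaussian vectors $z_i$. For $j<k$, let $X_j(\theta)$ be the resulting function $\Phi_j$, evaluated at the unperturbed chain $x_j$.

The function $X_{k-1}$ is convex in $\theta$. By (2.3),
$$X_{k-1}'(0)=N\sqrt a\,A\cdot(\bar p-V_k),\qquad\mathbf EX_{k-1}'(0)=X_{-1}'(0).$$
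The covariance $\Sigma_k$ changes by $N(2\theta\sqrt aA+\theta^2A^2)\cdot R$, and $b=0$ remains optimal. So Theorem 2 and (2.3) give
$$X_{-1}(\theta)\le X_{-1}(0)+\theta X_{-1}'(0)+N\theta^2.$$
With $\Delta_j=X_j(\theta)-X_j(0)$, we obtain
$$\theta\big(X_{k-1}'(0)-X_{-1}'(0)\big)\le\Delta_{k-1}-\Delta_{-1}+N\theta^2.\tag{4.5}$$

For $1\le j<k$, the recursion gives $\mathbf E[e^{\zeta_j(\Delta_j-\Delta_{j-1})}|\mathcal F_{j-1}]=1$. Hence $\mathbf E(\Delta_j-\Delta_{j-1})_+\le1/\zeta_j$. Next, $X_0(\theta)$ is a 1-Lipschitz function of $H_N$ for the supremum norm, with mean $X_{-1}(\theta)$. The Gaussian Poincaré inequality gives $\mathbf E|\Delta_0-\Delta_{-1}|=O(\sqrt N)$.

The left side of (4.5) is centered, so its $L^1$ norm is twice the mean of its positive part. Taking $\theta=N^{-1/4}$ and letting $A$ run over a basis, we get $\mathbf E|V_k-\mathbf EV_k|=O(N^{-1/4})$. Since
$$w\,\mathbf E[Q_k|\mathcal F_{k-1}]=V_k-\mathbf E[V_{k+1}|\mathcal F_{k-1}],$$
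it follows that $\mathbf E[Q_k|\mathcal F_{k-1}]-p_k\to0$ in $L^1$.

The matrix $\mathbf E[Q_{k+1}|\mathcal F_k]-Q_k$ is positive semidefinite, so its norm is at most its trace. That trace has mean $d_k$. Also $|p_{k+1}-p_k|\le d_k$. Therefore
$$\mathbf E|Q_k-p_k|\le2d_k+o(1)\qquad(0\le k<K).\tag{4.6}$$

*Step 2: fluctuations of $R$ around $Q_k$.* Let $\Gamma_k$ be the covariance matrix of $\sigma\in\mathbb R^{DN}$ under $\pi_k$. Write $R-Q_k=R(\sigma-m_k,\sigma')+R(m_k,\sigma'-m_k)$. The two terms are uncorrelated under $\langle\cdot\rangle_k$. Summing the variances of their entries gives
$$\langle|R-Q_k|^2\rangle_k\le2D\|\Gamma_k\|_{\rm op}/N.$$

Condition on $H_N$ and write $x_k(\sigma)=H_N(\sigma)+y_k\cdot\sigma$, with $y_k\in\mathbb R^{DN}$. Let $\varphi_k(y_k)=\Phi_k(x_k)$, so that $\nabla\varphi_k(y_k)=m_k$. Let $\Lambda$ be the top eigenvalue of $\nabla^2\varphi_k(y_k)$. By (2.2), $\zeta_{k+1}\|\Gamma_k\|_{\rm op}\le\Lambda$.

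For $k<K$, the conditional density of $y_{k+1}$ is proportional to
$$y\mapsto\exp\big(\zeta_{k+1}\varphi_{k+1}(y)-|y|^2/(2a)+y\cdot y_k/a\big).$$
The logarithm of its normalizing constant is $\zeta_{k+1}\varphi_k(y_k)+|y_k|^2/(2a)$ plus a constant. Differentiate this twice in $y_k$, and differentiate $m_k=\mathbf E[m_{k+1}|\mathcal F_k]$ once. This gives
$$\operatorname{Cov}(y_{k+1}|\mathcal F_k)=aI+a^2\zeta_{k+1}\nabla^2\varphi_k,\qquad\operatorname{Cov}(m_{k+1},y_{k+1}|\mathcal F_k)=a\nabla^2\varphi_k .$$
Cauchy–Schwarz in the direction of the top eigenvector yields
$$\operatorname{tr}\operatorname{Cov}(m_{k+1}|\mathcal F_k)\ge\frac{a\Lambda^2}{1+a\Lambda}\ge\Lambda-\frac1a .$$
The left side has mean $Nd_k$. Hence $\mathbf E\langle|R-Q_k|^2\rangle_k\le2Dd_k/\zeta_{k+1}+o(1)$, and
$$\sum_{k<K}w\,\mathbf E\langle|R-Q_k|\rangle_k\le\sqrt{2Dw}\sum_{k<K}\sqrt{\frac{d_k}{k+1}}+o(1)\le\sqrt{2Dw(1+\log K)}+o(1).$$
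Add (4.6), and bound the term $k=K$ by $2w$. ∎

### 4.3 The free energy of an orbit

For finitely supported $\nu$, let $p^q=\sum_s\lambda_sp^{q,s}$, where $p^{q,s}$ is the path $p$ associated with $G_1(0,q;\nu_s)$.

**Proposition 6.** *The function $g$ is continuous. If $\mathsf u_N$ is uniform on an orbit whose empirical laws converge to $\nu$, then $G_N(1,0;\mathsf u_N)\to g(\nu)$. If $\nu$ is finitely supported, then for all $q\in\mathcal Q$,*
$$g(\nu)\ge\psi_\nu(q)-(p^q,q)+\int_0^1\xi(p^q).\tag{4.7}$$

*Proof.* For finitely supported $\nu'$, let $\nu'_N$ be the corresponding product measure on $\mathbb B^N$. Sample a configuration from $\nu'_N$ and match it optimally, within each species, to a point of the orbit. Then apply the same uniform species-preserving permutation to both. The law of large numbers gives
$$\limsup_N\mathsf d(\mathsf u_N,\nu'_N)\le\sum_s\lambda_sW_1(\nu_s,\nu'_s),\tag{4.8}$$
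where $W_1$ is the Wasserstein distance.

At $t=0$ and with reference measure $\nu'_N$, take for $b$ the sum of the single-site minimizers. The chain then factorizes over sites and satisfies (2.4), so this $b$ is optimal. Thus $G_N(0,q;\nu'_N)\to\psi_{\nu'}(q)$. With (4.3) and (4.8), this gives
$$G_N(0,q;\mathsf u_N)\to\psi_\nu(q).\tag{4.9}$$

Define $\tilde g$ like $g$, but with the supremum over all $p\in\mathcal Q$ with $\operatorname{tr}p\le1$, and the infimum over $q\in\mathcal Q$ with $q\preceq MI$. Then $\tilde g\ge g$, and $\tilde g$ is continuous by (4.3). We show that
$$\tilde g(\nu)\le\liminf_NG_N(1,0;\mathsf u_N)\le\limsup_NG_N(1,0;\mathsf u_N)\le g(\nu).$$

*Lower bound.* First let $\nu$ be finitely supported. For the chain defining $G_N(0,q;\nu_N)$, the overlap under $\mathbf E\langle\cdot\rangle_k$ is an average of independent bounded matrices. It therefore converges in probability to $p_k^q$. Inequality (4.1) from $(0,q)$ to $(1,0)$ gives
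$$\liminf_NG_N(1,0;\nu_N)\ge\psi_\nu(q)-(p^q,q)+\int\xi(p^q).\tag{4.10}$$

Fix $p\in\mathcal Q$ with $\operatorname{tr}p\le1$. Let $q$ minimize $\psi_\nu(q)-(p,q)$ over the compact convex set of paths $q\preceq MI$ with the same $\zeta$ as $p$. By (1.1), the path
$$q'=\int_0^1\nabla\xi\big(p+\theta(p^q-p)\big)\,d\theta$$
belongs to this set. The first-order condition $(p^q-p,q'-q)\ge0$ reads
$$\int\xi(p^q)-\int\xi(p)\ge(p^q-p,q).$$
So the right side of (4.10) is at least $\psi_\nu(q)-(p,q)+\int\xi(p)$. Hence $\liminf_NG_N(1,0;\nu_N)\ge\tilde g(\nu)$. By (4.3), (4.8) and the continuity of $\tilde g$, the lower bound follows for orbits and for every $\nu$.

*Upper bound.* Fix $K$, and let $p^N$ be the path associated with $G_N(1,q^K;\mathsf u_N)$. Apply (4.1) from $(1,q^K)$ to $(0,q)$. Using (4.2), Lemma 5 and $\|q^K\|_{L^1}\le\sqrt D/K$, we get for every $q\in\mathcal Q$
$$G_N(1,0;\mathsf u_N)\le G_N(0,q;\mathsf u_N)-(p^N,q)+\int\xi(p^N)+M\varepsilon_K+\frac{2\sqrt D}K+o(1).$$
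Pass to a subsequence that realizes the upper limit and along which $p^N\to p$. The limit $p$ does not depend on $q$, and $p\preceq\bar p_\nu$. Use (4.9), take the infimum over $q$, and let $K\to\infty$. This proves the upper bound.

It follows that $g=\tilde g$ is continuous and is the limit. Finally, (4.10), (4.3) and (4.8) give (4.7). ∎

### 4.4 Summing over orbits

Suppose first that the $P_s$ have finite support. There are polynomially many orbits, and an orbit with empirical laws $\nu$ has probability $\exp(-N\sum_s\lambda_s\operatorname{Ent}(\nu_s|P_s)+o(N))$, uniformly. By Gaussian concentration, $F_N$ differs by $o(1)$ from the largest of the free energies restricted to one orbit. The convergence in Proposition 6 is uniform over orbits, by compactness. With (4.4), this proves Theorem 3 in this case.

In general, push each $P_s$ forward by a measurable map with finite range that moves points by at most $\varepsilon$. By Gaussian interpolation and the uniform continuity of $U$, this changes $F_N$ by $o_\varepsilon(1)$, uniformly in $N$.

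The variational formula also changes by $o_\varepsilon(1)$. Indeed, pushing forward decreases relative entropy, and every measure that is absolutely continuous with respect to the image of $P_s$ lifts to one with the same relative entropy. The other terms are uniformly continuous in $\nu$. The maximum is attained by upper semicontinuity. ∎

## 5. Proof of Theorem 1

### 5.1 One spin

In this subsection $D=1$ and we drop the species index. Let $q$ be a step path with values in $[0,T]$, and put $\zeta(t)=\operatorname{Leb}\{u:q(u)\le t\}$. Appending a level of weight zero, we may assume $q_K=T$.

Suppose that $\nu$ has finite support. Let $b$ be the minimizer in the definition of $\psi_\nu(q)$, and let $\phi(x)=\log\int e^{x\sigma+b(\sigma)}d\nu$. By the Cole–Hopf transformation,
$$\psi_\nu(q)=T\bar r-2\Big(\Phi(0,0)-\int b\,d\nu\Big),$$
where
$$-\partial_t\Phi=\tfrac12\big(\Phi_{xx}+\zeta(t)\Phi_x^2\big),\qquad\Phi(T,\cdot)=\phi.$$
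We have $|\Phi_x|\le1$. Since any time can be made a level of the recursion, (2.2) gives $0\le\Phi_{xx}\le1$. Define the *canonical* random measure for $(\nu,q)$ by
$$X_t=B_t+\int_0^t\zeta(v)\Phi_x(v,X_v)\,dv,\qquad d\pi=e^{\sigma X_T+b(\sigma)-\phi(X_T)}\,d\nu.\tag{5.1}$$

On $[q_{k-1},q_k]$, with $q_{-1}=0$, the process $X$ is the Doob transform of Brownian motion by $e^{\zeta_k\Phi}$. So $x_k(\sigma)=b(\sigma)+\sigma X_{q_k}$ is the chain of Section 2. By Itô's formula, $\Phi_x(t,X_t)$ is a martingale with differential $\Phi_{xx}\,dB$ and terminal value $\int\sigma\,d\pi$. It therefore equals $\alpha(t)$. Consequently, for the canonical measure,
$$\mathbb E\pi=\nu,\qquad p^q(u)=\gamma(q(u)),\qquad\gamma\text{ is 1-Lipschitz}.\tag{5.2}$$

**Lemma 7.** *For every probability measure $\nu$ on $[-1,1]$ and every $\mathcal B_T$-measurable $\pi$ with $\mathbb E\pi=\nu$,*
$$\psi_\nu(q)\le T\bar r-\int_0^1\!\!\int_{q(u)}^T\gamma(t)\,dt\,du-2\,\mathbb E\big[\alpha(T)B_T-\operatorname{Ent}(\pi|\nu)\big].$$
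*Equality holds if $\nu$ has finite support and $\pi$ is canonical.*

*Proof.* The double integral equals $\int_0^T\zeta\gamma$. Let $\nu$ have finite support, and put $Y_t=B_t+\int_0^t\zeta\alpha$. Itô's formula gives
$$\mathbb E\phi(Y_T)=\Phi(0,0)+\mathbb E\int_0^T\zeta\,\big(\alpha\Phi_x-\tfrac12\Phi_x^2\big)(t,Y_t)\,dt\le\Phi(0,0)+\frac12\int_0^T\zeta\gamma .$$
The Gibbs variational principle gives
$$\phi(Y_T)\ge\alpha(T)Y_T+\int b\,d\pi-\operatorname{Ent}(\pi|\nu).$$
The martingale property gives $\mathbb E[\alpha(T)Y_T]=\mathbb E[\alpha(T)B_T]+\int_0^T\zeta\gamma$. Together these prove the inequality. For the canonical measure, $Y=X$ and both inequalities are equalities.

For general $\nu$, push $\pi$ forward by a finite-range map within $\varepsilon$ of the identity. The entropy term does not increase, and all other terms converge as $\varepsilon\to0$. ∎

### 5.2 Reduction to fixed $\nu$, and the lower bound

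For $\pi\in\Pi$ and $\nu=\mathbb E\pi$, put
$$\mathcal E(\pi)=\sum_s\lambda_s\mathbb E\big[\alpha_s(T_s)B_{T_s}-\operatorname{Ent}(\pi_s|\nu_s)\big].$$
We have $\mathbb E\operatorname{Ent}(\pi_s|P_s)=\mathbb E\operatorname{Ent}(\pi_s|\nu_s)+\operatorname{Ent}(\nu_s|P_s)$. So Theorem 1 follows from Theorem 3 once we prove, for every $\nu$,
$$\tfrac12\xi(\lambda\bar r)-\tfrac12g(\nu)=\max_{\pi\in\Pi:\ \mathbb E\pi=\nu}\Big\{\mathcal E(\pi)+\tfrac12\min\mathcal O_\pi\Big\}.\tag{5.3}$$

Fix $\pi$ with $\mathbb E\pi=\nu$. Let $p\preceq\bar p_\nu$ be in $\mathcal Q$, and write its diagonal entries as $\lambda_sr_s(u)$, so that $r_s(u)\in[0,1]$. Let $q=\operatorname{diag}(q_s)\in\mathcal Q$ with $q_s\le T_s$. Say that $q$ is *matched* to $p$ if, for all $s$ and $u$,
$$\gamma_s\le r_s(u)\text{ on }[0,q_s(u)),\qquad\gamma_s\ge r_s(u)\text{ on }(q_s(u),T_s].$$
In that case $r_s(u)q_s(u)+\int_{q_s(u)}^{T_s}\gamma_s=\int_0^{T_s}\max\{r_s(u),\gamma_s\}$. Lemma 7 then gives
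$$\frac12\xi(\lambda\bar r)-\frac12\Big[\psi_\nu(q)-(p,q)+\int\xi(p)\Big]\ge\mathcal E(\pi)+\frac12\int_0^1\mathcal O_\pi(r(u))\,du,\tag{5.4}$$
with equality if each $\pi_s$ is canonical for $(\nu_s,q_s)$.

Since $\gamma_s$ is nondecreasing, every $p$ has a matched path, namely $q_s(u)=\operatorname{Leb}\{t\le T_s:\gamma_s(t)<r_s(u)\}$. By the definition of $g$, (5.4) shows that the left side of (5.3) is at least $\mathcal E(\pi)+\frac12\min\mathcal O_\pi$.

### 5.3 Near-maximizers

Let $\nu$ be finitely supported and $n\ge1$. Consider the grid $\mathbb G=\prod_s\{jT_s/n:0\le j\le n\}$. For a probability measure $\mu$ on $\mathbb G$, let $q_s$ be the quantile function of its $s$-th marginal, and let $\pi_s$ be canonical for $(\nu_s,q_s)$. Define
$$J_\mu(y)=\mathcal O_\pi\big((\gamma_s(y_s))_s\big),\qquad y\in\mathbb G.$$

Take the grid points as the levels of each $q_s$. The parameters $\zeta$ then depend continuously on $\mu$, and hence so do $b$, $\gamma_s$ and $J_\mu$. Apply Kakutani's fixed point theorem to the map sending $\mu$ to the set of probability measures supported on the minimizers of $J_\mu$. We obtain $\mu$ with
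$$\int J_\mu\,d\mu=\min_{\mathbb G}J_\mu.$$

The function $J_\mu$ is a sum of functions of one coordinate, minus $\xi((\lambda_s\gamma_s(y_s))_s)$. The latter is a nonnegative combination of products of nonnegative nondecreasing functions of one coordinate. Among couplings of given marginals, the mean of such a product is largest for the quantile coupling. This follows from the layer-cake formula and $\mathbb P(\bigcap_sA_s)\le\min_s\mathbb P(A_s)$. With $r_s(u)=\gamma_s(q_s(u))$, we deduce
$$\int_0^1\mathcal O_\pi(r(u))\,du\le\int J_\mu\,d\mu=\min_{\mathbb G}J_\mu.$$

Next, for almost every $r_s$,
$$\partial_{r_s}\mathcal O_\pi(r)=\lambda_s\big(\operatorname{Leb}\{t\le T_s:\gamma_s(t)<r_s\}-\partial_s\xi(\lambda r)\big),$$
and $0\le\partial_s\xi(\lambda r)\le T_s$. This derivative is bounded by $\lambda_sT_s$ in absolute value. It is nonpositive for $r_s<\gamma_s(0)$ and nonnegative for $r_s>\gamma_s(T_s)$. So $\mathcal O_\pi$ has a minimizer in $\prod_s[\gamma_s(0),\gamma_s(T_s)]$. As $\gamma_s$ is 1-Lipschitz,
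$$\min_{\mathbb G}J_\mu\le\min\mathcal O_\pi+\frac1n\max_sT_s^2.$$

By (5.2), $p^q=\operatorname{diag}(\lambda_sr_s)$ and $q$ is matched to $p^q$. Combining (4.7) with the equality case of (5.4) gives
$$\tfrac12\xi(\lambda\bar r)-\tfrac12g(\nu)\le\mathcal E(\pi)+\tfrac12\min\mathcal O_\pi+\frac1{2n}\max_sT_s^2.\tag{5.5}$$

### 5.4 A maximizer on Wiener space

Let $\nu$ be arbitrary and choose finitely supported $\nu^n\to\nu$. Let $\pi^n$ be canonical measures satisfying (5.5) for $\nu^n$ and $n$. Fix a species, drop its index, and write $X^n,b^n,\phi^n$ for the objects in (5.1).

The drift in (5.1) is bounded by 1 and is 1-Lipschitz in space. Hence $|X^n_T-B_T|\le T$, and by Gronwall's lemma $X^n_T$ is an $e^T$-Lipschitz function of the path $B\in C([0,T])$. This space is separable, so along a subsequence $X_T^n$ converges for every path, say to $X$.

Add a constant to $b^n$ so that $\phi^n(0)=0$. Then $|\phi^n(x)|\le|x|$. The identity $\mathbb E\pi^n=\nu^n$ says that, on the support of $\nu^n$,
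$$b^n(\sigma)=-\log\mathbb E\,e^{\sigma X^n_T-\phi^n(X_T^n)}.$$
Use this formula to extend $b^n$ to $[-1,1]$. Since $|X^n_T|\le|B_T|+T$, these extensions are uniformly bounded and uniformly Lipschitz. Along a further subsequence they converge uniformly to some $b$.

Set $\phi(x)=\log\int e^{x\sigma+b}d\nu$ and $d\pi=e^{\sigma X+b-\phi(X)}d\nu$. For every path, $\pi^n\to\pi$ weakly and
$$\operatorname{Ent}(\pi^n|\nu^n)=\int\big(\sigma X^n_T+b^n-\phi^n(X^n_T)\big)\,d\pi^n\longrightarrow\operatorname{Ent}(\pi|\nu).$$
These entropies are bounded by $2|B_T|$ plus a constant.

Do this for every species. Dominated convergence gives $\mathbb E\pi=\nu$ and $\mathcal E(\pi^n)\to\mathcal E(\pi)$. It also gives $\alpha_s^n(T_s)\to\alpha_s(T_s)$ in $L^2$, so that $\mathcal O_{\pi^n}\to\mathcal O_\pi$ uniformly. Since $g$ is continuous, (5.5) passes to the limit:
$$\tfrac12\xi(\lambda\bar r)-\tfrac12g(\nu)\le\mathcal E(\pi)+\tfrac12\min\mathcal O_\pi.$$
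Together with Section 5.2, this proves (5.3), and hence Theorem 1. ∎

## References

1. J.-C. Mourrat, *Un-inverting the Parisi formula*, arXiv:2308.10715.
2. H.-B. Chen, V. Issa, J.-C. Mourrat, *The convex structure of the Parisi formula for multi-species spin glasses*, arXiv:2508.06397.
3. V. Issa, *A Hopf-like formula for mean-field spin glass models*, preprint, 2024.
4. J. Boursier, J.-C. Mourrat, *Free energy of non-convex multi-species Ising spin glasses with external fields*, arXiv:2610.18350.
5. H.-B. Chen, V. Issa, J.-C. Mourrat, *Free energy of non-convex multi-species spin glasses with centered Ising spins*, arXiv:2606.16636.
6. F.-H. Ho, *A concavity theorem for the Parisi PDE*, arXiv:2606.15432.
7. F.-H. Ho, *Convergence of the free energy of vector spin glasses with non-convex interactions*, arXiv:2609.39307.
8. H.-B. Chen, F.-H. Ho, V. Issa, *A formula for the free energy of non-convex vector spin glasses*, arXiv:2610.18744.
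9. H.-B. Chen, V. Issa, J.-C. Mourrat, *The convex structure of the Crisanti–Sommers formula for multi-species spin glasses*, arXiv:2612.07384.
10. P. M. Aronow, P. Lopatto, *Quantitative Parisi formulas and fluctuations in the Sherrington–Kirkpatrick model*, arXiv:2609.09103.
11. D. Cordero-Erausquin, M. Fradelizi, B. Maurey, *The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems*, J. Funct. Anal. 214 (2004).
12. H.-B. Chen, J.-C. Mourrat, J. Xia, *Statistical inference of finite-rank tensors*, Ann. H. Lebesgue 5 (2022).
13. A. Auffinger, W.-K. Chen, *The Parisi formula has a unique minimizer*, Comm. Math. Phys. 335 (2015).
14. A. Jagannath, I. Tobasco, *A dynamic programming approach to the Parisi functional*, Proc. Amer. Math. Soc. 144 (2016).
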